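\documentclass{amsart}
\usepackage{amssymb,latexsym}
\usepackage{amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Le}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\pf}{\noindent{\bf Proof. }}

\begin{document}
\title[The degenerate complex Monge-Amp\`ere equation]{Regularity of the degenerate complex Monge-Amp\`ere equation on manifolds with arbitrary boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The geodesic equations in the spaces of K\"ahler and of Sasakian metrics are Dirichlet problems for a degenerate complex Monge-Amp\`ere equation. Chen \cite{Chen} and Guan-Zhang \cite{GZ} solved them with a bound on the Laplacian, and the bound was later extended to all second derivatives \cite{CTW1, Chu}. These results rely on a special feature of the problem: its boundary is Levi-flat. This paper treats the same regularity question with no condition on the shape of the boundary, and with the optimal exponent in the condition on the right hand side.

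Let $(X,\omega)$ be a Hermitian manifold of complex dimension $n\ge 2$, and let $M\Subset X$ be a domain with nonempty boundary. For a real $(1,1)$-form $\chi$, not necessarily closed, write $\chi_u=\chi+\ddb u$. Given $f\ge 0$, we consider
\begin{equation}\label{DP}
\left\{
\begin{array}{ll}
\chi_u^n=f\omega^n,\quad \chi_u\ge 0 & \mbox{in } M,\\
u=\underline u & \mbox{on } \partial M,
\end{array}\right.
\end{equation}
where $\underline u$ is a subsolution, that is,
\begin{equation}\label{sub}
\chi_{\underline u}>0,\qquad \chi_{\underline u}^n\ge f\omega^n\quad\mbox{on } \overline M.
\end{equation}
If the data are smooth and $f>0$ on $\overline M$, then (\ref{DP}) has a solution in $C^\infty(\overline M)$. This is Theorem 1.1 of Guan-Li \cite{GL}, which extends the work of Caffarelli-Kohn-Nirenberg-Spruck \cite{CKNS} and B. Guan \cite{BG}. When $f$ vanishes, solutions need not be $C^2$, and the rank of $\chi_u$ can drop; for geodesics see \cite{DL, XY}. The question is whether second derivatives stay bounded.

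The main obstacle is the double normal derivative. At a boundary point, take a unitary frame whose last vector is normal and which diagonalizes the complex tangential part of $A=\chi_u$, with eigenvalues $b_1,\dots,b_{n-1}$. The equation reads
\begin{equation}\label{normal}
A_{n\bar n}=\frac{f}{b_1\cdots b_{n-1}}+\sum_{i<n}\frac{|A_{i\bar n}|^2}{b_i}.
\end{equation}
If $\partial M$ is Levi-flat, or more generally weakly pseudoconcave, the subsolution bounds the $b_i$ from below. This is the case treated in \cite{Chen, GZ, Bou, CTW2}. Once the Levi form has a positive direction, $b_1$ can be arbitrarily small. For strongly pseudoconvex domains in $\mathbb C^n$, Krylov \cite{Kr} proved $C^{1,1}$ regularity when $f^{\frac1n}\in C^{1,1}$; see also \cite{ITW}. For the real Monge-Amp\`ere equation on uniformly convex domains, Guan-Trudinger-Wang \cite{GTW}, following P. Guan \cite{PG}, reached the optimal condition $f^{\frac1{n-1}}\in C^{1,1}$. In the complex setting this condition is known to bound the Laplacian on closed K\"ahler manifolds \cite{Bl1}, and it is the condition used in \cite{GZ} for a Levi-flat boundary.

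To our knowledge, two basic cases have remained open. One is the complex version of the theorem of \cite{GTW}, with general boundary values on a strongly pseudoconvex domain. The other is that of a boundary whose Levi form is indefinite or changes sign, even for $f=0$. We obtain second derivative bounds in both cases.

\begin{defi}
Borrowing the notation of \cite{GZ}, let $C^2_w(\overline M)$ be the space of $u\in C^1(\overline M)$ with $\Delta u\in L^\infty(M)$. Such a function is a solution of (\ref{DP}) if it takes the boundary values and the first line of (\ref{DP}) holds almost everywhere.
\end{defi}

A $C^2_w$ solution has bounded complex Hessian. It lies in $W^{2,q}(M)$ for all $q<\infty$, hence in $C^{1,\alpha}(\overline M)$ for all $\alpha<1$. Our main result is the following.

\begin{thm}\label{main}
Suppose $\partial M\in C^{3,1}$, $\chi\in C^{1,1}(\overline M)$, and $\underline u\in C^{3,1}(\overline M)$ satisfies (\ref{sub}).
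\begin{enumerate}
\item[(a)] If $f^{\frac1{n-1}}\in C^{1,1}(\overline M)$, then (\ref{DP}) has a unique solution $u\in C^2_w(\overline M)$.
\item[(b)] If $f^{\frac1{n}}\in C^{1,1}(\overline M)$, in particular if $f=0$, then (\ref{DP}) has a unique solution $u\in C^2_w(\overline M)$, and $u\in C^{1,1}(\overline M)$.
\end{enumerate}
\end{thm}

Neither the exponent in (a) nor the regularity of $\underline u$ can be relaxed (Remark \ref{sharp}). In case (a) we bound the complex Hessian in $M$ and the full real Hessian on $\partial M$. We do not know whether the real Hessian is also bounded in the interior in this case.

Theorem \ref{main} contains the theorem of \cite{GTW} and extends it to nonconvex domains. Since $\chi$ need not be closed, it also applies to Sasakian manifolds with arbitrary Reeb field, where it extends the regularity of geodesics to all Reeb-invariant domains with a subsolution. These consequences are in Section 6.

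\medskip

We bound each term of (\ref{normal}) separately, by proving
\begin{equation}\label{goal}
|A_{i\bar n}|^2\le Cb_i,\qquad f\le Cb_1\cdots b_{n-1}\qquad\mbox{on }\partial M.
\end{equation}
This plan comes from \cite{GTW}, as do the rescaling to boxes adapted to the $b_i$ and the induction over the $b_i$. In \cite{GTW} the rescaled solution is controlled through convexity: it lies above its tangent plane, and its gradient is bounded in the interior by its oscillation. Both properties fail for plurisubharmonic functions, and three new steps take their place. First, analytic discs through the boundary point show that the terms which would blow up under rescaling are small. Second, the Hopf lemma bounds the rescaled solution in $L^1$. Third, a two-constants estimate for $\log|\partial u/\partial z_i|$ turns the $L^1$ bound into a gradient bound that improves from each scale to the next.

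The paper is organized as follows. Section 2 reduces Theorem \ref{main} to a priori estimates. The gradient is estimated in Section 3. Section 4 proves (\ref{goal}) and is the main part of the work. The global second order estimates are in Section 5, and the applications in Section 6.

\section{Reduction to a priori estimates}

Replace $\chi$ by $\chi_{\underline u}$ and $u$ by $u-\underline u$. The new form $\chi$ is still $C^{1,1}$, and the problem becomes
\begin{equation}\label{DP0}
\chi_u^n=f\omega^n,\ \ \chi_u\ge0\ \mbox{ in } M,\qquad u=0\ \mbox{ on }\partial M,
\end{equation}
with $\chi>0$ and $\chi^n\ge f\omega^n$ on $\overline M$. Write $f=g^p$, where $p=n-1$ in case (a) and $p=n$ in case (b).

\begin{thm}\label{apriori}
Suppose $\partial M$, $\chi$ and $g$ are smooth, $g>0$ on $\overline M$, and $u\in C^\infty(\overline M)$ solves (\ref{DP0}). Then
\[
\|u\|_{C^1(\overline M)}+\sup_M|\Delta u|+\sup_{\partial M}|\nabla^2u|\le C.
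\]
If $p=n$, then also $\|u\|_{C^2(\overline M)}\le C$. The constant depends only on $\omega$, on $M$ up to fourth derivatives of a defining function, on $\|\chi\|_{C^2}$ and $\|g\|_{C^2}$, and on a positive lower bound for $\chi$.
\end{thm}

Constants with this dependence are called {\it universal}. We write $C$ and $c$ for large and small positive universal constants.

\medskip

\noindent{\bf Proof of Theorem \ref{main}, assuming Theorem \ref{apriori}.}
Mollifying a defining function, exhaust $M$ by smooth domains $M_j\Subset M$ with uniformly $C^4$ boundaries. Choose smooth $\chi_j$ and $g_j>0$ on $\overline M_j$, bounded in $C^2$ and converging uniformly to $\chi$ and $g$. After multiplying $g_j$ by a constant tending to $1$, we have $\chi_j^n\ge g_j^p\omega^n$. By \cite{GL} there are smooth solutions $u_j$, and Theorem \ref{apriori} applies to them uniformly. A subsequence converges to a Lipschitz function $u$ with $u=0$ on $\partial M$, $\chi_u\ge0$ and $\Delta u\in L^\infty$. Hence $u\in W^{2,q}(M)$ for all $q<\infty$. The Monge-Amp\`ere operator is continuous under uniform convergence \cite{BT}, so $u$ solves (\ref{DP0}). If $p=n$, then $u\in C^{1,1}(\overline M)$.

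For uniqueness, take a smooth function $\mu$ with no critical point on $\overline M$; one exists because $\partial M\neq\emptyset$. For large $K$ the $\chi$-trace of $\ddb e^{K\mu}$ is positive. So for small $t>0$ the function $\sigma=t(e^{K\mu}-\sup e^{K\mu})\le0$ satisfies $\chi_\sigma>0$ and $\chi_\sigma^n>\chi^n$. Let $u_1,u_2$ be solutions and put $v=(1-\epsilon)u_1+\epsilon\sigma$. By concavity of $\det^{1/n}$, we have $(\chi_v^n/\omega^n)^{1/n}\ge f^{1/n}+c\epsilon$ almost everywhere. Bony's maximum principle for $W^{2,q}$ functions \cite{Bony} shows that $v-u_2$ has no interior maximum. Thus $v\le u_2$, and $\epsilon\to0$ gives $u_1\le u_2$. The reverse inequality follows by symmetry. \qed

\medskip

From now on we are in the setting of Theorem \ref{apriori}. In a holomorphic chart, let $A=(A_{i\bar j})$ be the matrix of $\chi_u$, so that $\det A=\phi:=f\det(\omega_{i\bar j})$. Set
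\[
L=A^{i\bar j}\partial_i\partial_{\bar j},\qquad \F=\sum_iA^{i\bar i},\qquad |\partial v|_A^2=A^{i\bar j}v_iv_{\bar j}.
\]
Subscripts on functions denote ordinary derivatives. Since $\chi>0$,
\begin{equation}\label{Lu}
Lu\le n-c\F.
\end{equation}
The arithmetic-geometric mean inequality gives, for real $v$ and $t>0$,
\begin{equation}\label{amgm}
\F\ge n\phi^{-\frac1n}\ge c,\qquad \F+t|\partial v|_A^2\ge n\big(t|\partial v|^2/\phi\big)^{\frac1n}.
\end{equation}

Near a boundary point, a polynomial change of degree two gives holomorphic coordinates $z=(z',z_n)$, $z_n=x+\sqrt{-1}y$, centered at that point, in which $M=\{r>0\}$ and
\begin{equation}\label{chart}
r=x-\rho(z',y),\qquad \rho=\Le(z')+O(|z'|^3+|y|^3),\qquad \|\rho\|_{C^4}\le C.
\end{equation}
Here $\Le$ is a Hermitian form, the Levi form. We also use the flattened coordinates $(z',y,r)$. Their coordinate vector fields are $\partial_r=\partial_x$ and the tangential fields $T=\partial_\alpha+\rho_\alpha\partial_x$, where $\alpha$ is $y$ or the real or imaginary part of some $z_i$, $i<n$. We write $T_y$ for the first of these and $T_i$ for either of the two belonging to $z_i$. Let $|DV|$ be the maximum of $|\partial_rV|$ and all the $|TV|$. Put $\Gamma=\{r=0\}$ and
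\[
Q_\delta=\{|z_i|\le\delta\ (i<n),\ |y|\le\delta,\ 0\le r\le\delta\},\qquad \ell_q=|z'-z'(q)|^2+(y-y(q))^2 .
\]
Let $d$ be the distance to $\partial M$.

\begin{lem}\label{glaeser}
We have $d\,|\nabla f^{\frac1n}|\le C$ in $M$. Near the center of a boundary chart,
\[
|Tg|\le C\sqrt g,\qquad r|\partial_rg|\le C(g+r\sqrt g),\qquad |T\phi^{\frac1n}|\le C.
\]
\end{lem}

\pf If a coordinate segment of half-length $t$ about a point lies in $\overline M$, then Taylor's formula and $g\ge0$ bound the derivative of $g$ along it by $g/t+Ct$. In any direction we can take $t=\min(cd,\sqrt g)$, so $|\nabla g|\le C(g/d+\sqrt g)$. In the direction $T$ we can take $t=\min(c,\sqrt g)$. The assertions on $f^{1/n}=g^{p/n}$ and $\phi^{1/n}$ follow since $p/n\ge\frac12$. \qed

\medskip

The next computation will be used three times.

\begin{lem}\label{log}
Let $F$ be a complex function and $\Theta$ a real function. At a point where $F\ne0$ and $d(\log|F|^2-\Theta)=0$,
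\begin{equation}\label{log1}
L\log|F|^2\ge-\frac2{|F|}\big(|LF|+|A^{i\bar j}\Theta_iF_{\bar j}|\big).
\end{equation}
Suppose further that $A_{i\bar j}=\chi_{i\bar j}+V_{i\bar j}$, $\det A=\phi$, and $F=V_e$ for some index $e$. If $\sum_j|\chi_{e\bar j}|+\sum_{i,j}|\partial_e\chi_{i\bar j}|\le m$, then
\begin{equation}\label{log2}
L\log|F|^2\ge-\frac2{|F|}\big(|(\log\phi)_e|+|\Theta_e|+m\F+m\sqrt{\F}\,|\partial\Theta|_A\big).
\end{equation}
\end{lem}

\pf We have $L\log|F|^2=2\re\,(LF/F-A^{i\bar j}F_iF_{\bar j}/F^2)$. Substitute $F_i/F=\Theta_i-\overline{F_{\bar i}}/\bar F$ and drop the nonnegative term $2A^{i\bar j}\overline{F_{\bar i}}F_{\bar j}/|F|^2$. This gives (\ref{log1}). For (\ref{log2}), use $LV_e=(\log\phi)_e-A^{i\bar j}\partial_e\chi_{i\bar j}$ and $F_{\bar j}=A_{e\bar j}-\chi_{e\bar j}$. \qed

\section{$C^1$ estimate}

By the maximum principle, $u$ lies between the subsolution $0$ and the solution of ${\rm tr}_\omega\chi_H=0$ with $H|_{\partial M}=0$. Therefore
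\begin{equation}\label{C0}
0\le u\le Cd.
\end{equation}
In particular the gradient is bounded on $\partial M$. The global bound is a variant of B\l ocki's estimate \cite{Bl2}. We use the power $u^{1/n}$ in the test function because $f^{1/n}$ need not be Lipschitz up to the boundary.

\begin{pro}\label{grad}
$|\nabla u|\le C$ on $\overline M$.
\end{pro}

\pf Maximize $\log|\partial u(\xi)|^2-\Lambda u^{1/n}$ over unit $(1,0)$-vectors $\xi$ on $\overline M$, where $\Lambda\ge1$ will be universal. If $u=0$ at the maximum point, the gradient there is bounded by (\ref{C0}). Otherwise choose coordinates with $\omega_{i\bar j}=\delta_{ij}$ and $\xi=\partial_1$ at the point. With $F=u_1$ and $\Theta=\Lambda u^{1/n}+\log\omega_{1\bar1}$, the function $\log|F|^2-\Theta$ has a local maximum there, and $|F|=|\partial u|$. We may assume $|F|\ge1$.

Put $\G=\F+|\partial u|_A^2/u$. By (\ref{Lu}) and (\ref{amgm}),
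\[
-L\Theta\ge\Lambda u^{\frac1n-1}(c\G-1)-C\F,\qquad \G\ge n\big(|F|^2/(u\phi)\big)^{\frac1n}.
\]
Lemma \ref{glaeser} and (\ref{C0}) give $|(\log\phi)_1|\le C\phi^{-1/n}/u\le Cu^{\frac1n-1}\G$. Moreover,
\[
|\Theta_1|\le C\Lambda u^{\frac1n-1}|F|,\qquad \F+\sqrt\F\,|\partial\Theta|_A\le C\Lambda u^{\frac1n-1}\G .
\]
Inserting these in (\ref{log2}) and dividing by $u^{\frac1n-1}$, we get
\[
0\ge\big(c\Lambda-C-C\Lambda/|F|\big)\G-C\Lambda .
\]
Fix $\Lambda$ large. Since $\G\ge c|F|^{2/n}$, it follows that $|F|\le C$. \qed

\section{$C^{1,1}$ boundary estimate}

We begin with the mixed derivative estimate of \cite{CKNS, BG}, in a form that also applies after rescaling.

\begin{lem}\label{mixed}
On a box $Q_\delta$, let $A_{i\bar j}=\chi_{i\bar j}+V_{i\bar j}>0$, $\det A=\phi$, and $V=0$ on $\Gamma$. Suppose that $\|\rho\|_{C^3}$, $\|\chi\|_{C^1}$, $|DV|$, $\phi$ and $|T\phi^{1/n}|$ are at most $C$, and that some function $v$ satisfies
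\begin{equation}\label{barrier}
cr\le v\le Cr,\qquad Lv\le-c\F .
\end{equation}
Then $|TV|\le C'r$ on $Q_{\delta/2}$, where $C'$ depends only on $n,c,C,\delta$.
\end{lem}

\pf Differentiating the equation and using (\ref{amgm}),
\[
L(TV)=O(\F)+2\re\big(A^{i\bar j}(\rho_\alpha)_iV_{x\bar j}\big).
\]
Let $Y=T_yV$. From $\partial_x=2\partial_n+\sqrt{-1}\partial_y$ we obtain
\[
(1+\sqrt{-1}\rho_y)V_{x\bar j}=2(A_{n\bar j}-\chi_{n\bar j})+\sqrt{-1}\,(Y_{\bar j}-\rho_{y\bar j}V_x).
\]
Hence $|L(TV)|\le C\F+C\sqrt\F\,|\partial Y|_A$ for every $T$, including $T_y$. It follows that $L(Y^2)\ge|\partial Y|_A^2-C\F$, and so $L(\pm TV+Y^2)\ge-C\F$. The function $\pm TV+Y^2$ is bounded and vanishes on $\Gamma$.

Let $q\in\Gamma\cap Q_{\delta/2}$. For small $c'$, the function $v+c'\ell_q$ is nonnegative, satisfies $L(v+c'\ell_q)\le-c\F/2$, and has a positive lower bound on $\partial Q_\delta\setminus\Gamma$. By the maximum principle, $\pm TV\le C'(v+c'\ell_q)$. Evaluate this on the segment $\{\ell_q=0\}$. \qed

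\medskip

Fix a boundary point and a chart (\ref{chart}). For $v=u+tr-\Lambda r^2$ we have
\[
Lv\le n-c\F+C(t+\Lambda r)\F-2\Lambda|\partial r|_A^2 .
\]
Choose $t$ small, then $\Lambda$ large, then $\delta\le t/(2\Lambda)$. By (\ref{amgm}) and (\ref{C0}), $v$ satisfies (\ref{barrier}) on $Q_\delta$. Hence
\begin{equation}\label{scale1}
|Tu|\le Cr
\end{equation}
in a neighborhood of $0$ of universal size. The tangential and mixed second derivatives of $u$ are therefore bounded on $\partial M$.

Let $B=(A_{i\bar j}(0))_{i,j<n}$. After a unitary change of $z'$, we may assume that $B$ is diagonal, with entries $0<b_1\le\dots\le b_{n-1}\le C$.

\begin{pro}\label{bdry}
We have $|A_{i\bar n}(0)|^2\le Cb_i$ for $i<n$, and $f(0)\le Cb_1\cdots b_{n-1}$. Consequently $|\nabla^2u|\le C$ on $\partial M$.
\end{pro}

The last assertion follows from the first two, since $\det A=\phi$ then bounds $A_{n\bar n}(0)$ as in (\ref{normal}). The first two occupy the rest of this section.

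\medskip

Let $w=u_x(0)$, so $0\le w\le C$. Since $u=0$ on $\Gamma$,
\[
B+w\Le=(\chi_{i\bar j}(0))_{i,j<n}\ge c_0I
\]
with $c_0$ universal. This has two consequences. First,
\begin{equation}\label{levi}
\Le(\xi)\ge c\quad\mbox{if }\ |\xi|=1\ \mbox{ and }\ B(\xi)\le c_0/2 .
\end{equation}
Second, there is a universal $t_0>0$ such that
\begin{equation}\label{pos}
B+t\Le\ge c(B+tI)\qquad\mbox{for } 0\le t\le w+2t_0 .
\end{equation}
Indeed, for $t\le w$ the left side is a convex combination of $B$ and $B+w\Le$. For $w\le t\le w+2t_0$ it is at least $c_0I/2$.

Set
\[
V=u-(w+l)r,\qquad \chi'=\chi+\ddb\big((w+l)r\big),
\]
where the real linear function $l(z')$ is chosen so that $\chi'_{i\bar n}(0)=0$ for $i<n$. Then $A=\chi'+\ddb V$, $\|\chi'\|_{C^2}\le C$, and
\[
V|_\Gamma=0,\qquad dV(0)=0,\qquad \chi'_{i\bar j}(0)=b_i\delta_{ij}\quad(i,j<n).
\]
The tangential second derivatives of $V$ vanish at $0$, so
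\begin{equation}\label{Ain}
|A_{i\bar n}(0)|\le\max|\partial_rT_iV(0)| .
\end{equation}
By (\ref{scale1}), $|TV|\le Cr$ near $0$. Fix a universal $\kappa_0\ge1$ which bounds both $b_{n-1}$ and $|\partial_rV|$.

Let $\gamma_{ij\bar k}=\partial_i\chi'_{j\bar k}(0)$ for $i,j,k<n$, and put $\gamma(\xi)=\sum\gamma_{ij\bar k}\xi_i\xi_j\bar\xi_k$. These coefficients would blow up in the rescaling below, unless they are small in the directions where $B$ is small. The next lemma is the first step in showing that they are.

\begin{lem}\label{line}
For every unit vector $\xi\in\mathbb C^{n-1}$, $|\gamma(\xi)|^2\le CB(\xi)$.
\end{lem}

\pf Write $b=B(\xi)$, $\gamma=\gamma(\xi)$ and $\lambda=\Le(\xi)$. We may assume $b\le c_0/2$, so $c\le\lambda\le C$. For small $t\in\mathbb C\setminus\{0\}$, restrict to the complex line $\tau\mapsto(\tau\xi,\lambda t\tau)$. On it
\[
r=\lambda\big(\re(t\tau)-|\tau|^2\big)+O(|\tau|^3).
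\]
Thus $r<0$ for $|\tau|=2|t|$. The open set $U=\{|\tau|<2|t|,\ r>0\}$ has its boundary in $\Gamma$, and it contains $s\bar t$ for small $s>0$.

On $U$ the coefficient of the restriction of $\chi'$ is $b+2\re(\gamma\tau)+O(|t|^2)$. Therefore
\[
Z=V+\big(b+C|t|^2+\re(\gamma\tau)\big)|\tau|^2
\]
is subharmonic on $U$, and $dZ(0)=0$. On $\partial U$ we have $V=0$ and $|\tau|^2=\re(t\tau)+O(|\tau|^3)$. Since
\[
2\re(\gamma\tau)\re(t\tau)=\re(\gamma t\tau^2)+\re(\gamma\bar t)|\tau|^2,
\]
it follows that on $\partial U$
\[
Z-\tfrac12\re(\gamma t\tau^2)\le m|\tau|^2,\qquad m:=b+\tfrac12\re(\gamma\bar t)+C'|t|^2 .
\]

Suppose $m<0$. Then $m|\tau|^2\le\frac m2\re(t\tau)$ on $\partial U$, and the maximum principle gives $Z\le\frac12\re(\gamma t\tau^2)+\frac m2\re(t\tau)$ in $U$. Along $\tau=s\bar t$ this contradicts $dZ(0)=0$. So $m\ge0$ for all small $t$. Take $t=-c\gamma$ with $c$ small. \qed

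\medskip

We now rescale. Let $h_0\le\min(1,c_0/2)$ be a small universal constant, fixed below. If $b_1>h_0$, Proposition \ref{bdry} follows from (\ref{scale1}). So we assume $b_1\le h_0$.

Call $(h,N)$ {\it admissible} if $0<h\le h_0$, $N\ge1$ and $\kappa:=Nh\le\kappa_0$. For such a pair set
\[
z_i=s_i\zeta_i,\quad s_i^2=\frac{h\kappa}{b_i+\kappa}\le h\quad(i<n),\qquad z_n=h\zeta_n,
\]
\[
\tilde V=\frac V{h\kappa},\qquad\tilde r=\frac rh,\qquad\tilde\rho=\frac\rho h .
\]
Let $\tilde\chi$ and $\tilde A$ be the pullbacks of $\chi'$ and $A$, divided by $h\kappa$. Then $\tilde A=\tilde\chi+\ddb\tilde V$ and
\[
\det\tilde A=\tilde\phi:=\frac{\phi}{N\prod_{i<n}(b_i+\kappa)} .
\]
In connection with rescaled objects, the symbols $x$, $y$, $T$, $\partial_r$, $D$, $Q_\delta$, $\ell_q$, $L$, $\F$ refer to $\zeta$, $\tilde r$ and $\tilde A$.

On $Q_1$ we have $|z'|\le C\sqrt h$ and $|z_n|\le Ch$. Taylor's formula gives
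\begin{align}
\tilde\rho&=\tilde\Le(\zeta')+O(\sqrt h)\quad\mbox{in } C^3, &\tilde\Le_{i\bar j}&=\Le_{i\bar j}s_is_j/h,\label{rhot}\\
\tilde\chi&=\tilde B+\Xi(\zeta')+O(1/N)\quad\mbox{in } C^1, &\tilde B&={\rm diag}\Big(\frac{b_i}{b_i+\kappa}\Big).\label{chit}
\end{align}
Here $\tilde B$ and $\Xi(\zeta')$ have zero last row and column, and $\Xi$ is the linear term
\[
\Xi(\zeta')(\xi,\bar\xi)=2\re\sum\frac{s_is_js_k}{h\kappa}\,\gamma_{ij\bar k}\,\zeta_i\xi_j\bar\xi_k .
\]
The entries $\tilde\chi_{j\bar n}$, $j<n$, are $O(1/N)$ in $C^1$ because $\chi'_{j\bar n}(0)=0$.

Let $W_k$ be the span of $e_1,\dots,e_k$, and let $\Sigma_k=W_k\oplus\mathbb Ce_n$. If $b_k\le h$, then $s_i^2\ge h/2$ for $i\le k$. In that case (\ref{levi}) gives $\tilde\Le\ge cI$ on $W_k$.

We fix a small universal $\delta_1$, and then $h_0$, as required in Lemmas \ref{hopf} and \ref{barr}. Since $|\tilde\rho|\le C(|\zeta'|^2+y^2)$, there is a universal $a>0$ such that the ball $\mathcal B=\{|\zeta-ae_n|\le a\}$ lies in $Q_{\delta_1}$ and $\tilde r\le2x$ on it. Let $\mathcal B'$ be the concentric ball of radius $a/2$.

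\begin{lem}\label{hopf}
Suppose $b_k\le h$. Let $\xi\in W_k$ be a unit vector, $\Sigma$ a complex subspace containing $\xi$ and $e_n$, and $m>0$.
\begin{enumerate}
\item[(i)] If $\tilde\chi(\xi,\bar\xi)\le m$ on $\Sigma\cap Q_1$, then $\tilde V\le Cm\tilde r$ on $\Sigma\cap Q_{\delta_1}$.
\item[(ii)] If the restriction of $\tilde\chi$ to $\Sigma$ is bounded by $m$ on $\Sigma\cap Q_1$, then $\int_{\Sigma\cap\mathcal B'}|\tilde V|\le Cm$.
\end{enumerate}
\end{lem}

\pf (i) Let $q\in\Sigma\cap Q_{\delta_1}$. On the disc $q+\tau\xi$, $|\tau|\le\frac12$, formula (\ref{rhot}) gives
\[
\tilde r=-\tilde\Le(\xi)|\tau|^2+O(\delta_1+\sqrt h),\qquad \tilde r_{\tau\bar\tau}=-\tilde\Le(\xi)+O(\sqrt h).
\]
So if $\delta_1$ and $h_0$ are small, the part of the disc where $\tilde r>0$ lies in $Q_1$ and has its boundary in $\Gamma$. On this part $\tilde V-Cm\tilde r$ is subharmonic, with zero boundary values.

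(ii) By (i) and $\tilde A>0$, the function
\[
Z=\tilde V-Cmx+Cm(|\zeta-ae_n|^2-a^2)
\]
is subharmonic and nonpositive on $\Sigma\cap\mathcal B$. Also $Z(0)=0$, and $Z_x(0)\ge-C'm$ because $d\tilde V(0)=0$. Put $J=\int_{\Sigma\cap\mathcal B'}|Z|$. The mean value inequality on balls of radius $3a/4$ gives $Z\le-cJ$ for $|\zeta-ae_n|\le a/4$. Comparison with a radial harmonic function on the remaining annulus gives $Z_x(0)\le-cJ$. Hence $J\le Cm$. \qed

\begin{lem}\label{data}
We have $f(0)\le Cb_1\cdots b_{n-1}$. For every admissible pair,
\begin{gather}
\|\tilde\chi-\tilde B\|_{C^1(Q_1)}\le CN^{-\frac12},\label{chismall}\\
\tilde\phi^{\frac1n}+|T\tilde\phi^{\frac1n}|+\tilde r\,|\partial_r\tilde\phi^{\frac1n}|\le CN^{-\frac1n}\quad\mbox{on } Q_1.\label{phismall}
\end{gather}
\end{lem}

\pf We first show that
\begin{equation}\label{gam}
|\gamma_{ij\bar l}|\le C\sqrt{b_k}\qquad\mbox{for } i,j,l\le k .
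\end{equation}
We may assume $b_k\le h_0$. Rescale with $h=b_k$ and $N=1$. For a unit vector $\xi\in W_k$, Lemma \ref{line} and (\ref{chit}) show that the restriction of $\tilde\chi$ to the plane $\mathbb C\xi\oplus\mathbb Ce_n$ is bounded. Apply Lemma \ref{hopf}(ii) to each such plane, and integrate over $[\xi]\in\mathbb P(W_k)$. This gives $\int_{\Sigma_k\cap\mathcal B'}|\tilde V|\le C$.

For $\zeta_0\in W_k$ with $|\zeta_0|\le a/8$, let $\vartheta\ge0$ be a radial bump function on $\Sigma_k$, of integral one and radius $a/8$, centered at $\zeta_0+ae_n$. Integrating by parts,
\[
0\le\int_{\Sigma_k}\vartheta\,\tilde A(\xi,\bar\xi)\le\Xi(\zeta_0)(\xi,\bar\xi)+C .
\]
The same holds for $-\zeta_0$, so $|\Xi(\zeta_0)(\xi,\bar\xi)|\le C$. Since $s_i^2\ge h/2$ for $i\le k$, polarization gives (\ref{gam}).

Now take any admissible pair, and let $k=\max(i,j,l)$. We have $\sqrt{b_k}\,s_k\le\sqrt{h\kappa}$, and the other two factors $s$ are at most $\sqrt h$. So $s_is_js_l|\gamma_{ij\bar l}|/(h\kappa)\le CN^{-1/2}$, and (\ref{chismall}) follows from (\ref{chit}).

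By Lemma \ref{glaeser}, $\sqrt g$ is Lipschitz in the tangential variables, and $g$ is Lipschitz in $r$. Thus any two points $q,q^*$ of the rescaled box $Q_1$ satisfy
\begin{equation}\label{harnack}
g(q^*)\le C(g(q)+h).
\end{equation}
Take $h=b_1$ and $N=1$. By (\ref{chismall}), Lemma \ref{hopf}(ii) applies with $\Sigma=\mathbb C^n$ and $m=C$. Testing against a bump function in $\mathcal B'$, we find a point $q$ where ${\rm tr}\,\tilde A\le C$, hence $\tilde\phi\le C$. This says that $g(q)^p\le Cb_1\cdots b_{n-1}$. Also $h^p\le b_1\cdots b_{n-1}$, because $p\ge n-1$. So (\ref{harnack}) gives $f(0)\le Cb_1\cdots b_{n-1}$.

Finally, for any admissible pair put $P=\prod_{i<n}(b_i+h)^{1/p}\ge h$. By (\ref{harnack}) and the bound on $f(0)$, we have $g\le CP$ on $Q_1$. In the rescaled coordinates, Lemma \ref{glaeser} then gives $|Tg|+\tilde r|\partial_rg|\le C\sqrt{Pg}$. Now $\tilde\phi$ equals $(g/P)^p\det(\omega_{i\bar j})$ times a constant not exceeding $1/N$. As $p/n\ge\frac12$, (\ref{phismall}) follows. \qed

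\medskip

Next we construct barriers in the rescaled box. Let $K_*=\min\{2,(w+2t_0)/\kappa\}$. Note that $K_*\ge c$.

\begin{lem}\label{barr}
There is a universal $c_1>0$ such that, for $0<K\le K_*$ and $N$ large in terms of $K$ and universal constants,
\begin{equation}\label{psh}
\tilde\chi-K\ddb(\tilde r-\tilde r^2)\ge c_1KI\qquad\mbox{on } Q_{\delta_1}.
\end{equation}
Suppose $|D\tilde V|\le1$ on $Q_1$ and $N$ exceeds a universal constant. Then $v=\tilde V+K_*(\tilde r-\tilde r^2)$ satisfies (\ref{barrier}) on $Q_{\delta_1}$, and $|T\tilde V|\le C\tilde r$ on $Q_{\delta_1/2}$.
\end{lem}

\pf Note that $\sqrt h\le CN^{-1/2}$. By (\ref{rhot}) and (\ref{chismall}), the left side of (\ref{psh}), evaluated on $\xi=(\xi',\xi_n)$, is
\[
\big(\tilde B+K(1-2\tilde r)\tilde\Le\big)(\xi')+2K|\partial\tilde r(\xi)|^2+O(N^{-\frac12})|\xi|^2 .
\]
The form $\tilde B+t\tilde\Le$ is the pullback of $B+t\kappa\Le$, divided by $h\kappa$. By (\ref{pos}), for $0\le t\le K_*$ it is at least
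\[
c\,{\rm diag}\Big(\frac{b_i+t\kappa}{b_i+\kappa}\Big)\ge\frac{ct}2\,I .
\]
Since $|\xi_n|\le C(|\xi'|+|\partial\tilde r(\xi)|)$, this proves (\ref{psh}).

By (\ref{psh}), $Lv\le n-c_1K_*\F$. By (\ref{phismall}), $\F\ge cN^{1/n}$. So $Lv\le-c\F$ for large $N$. The gradient bound gives $|\tilde V|\le\tilde r$. Moreover $u\ge0$, and $|l|\le t_0$ on $Q_1$ if $h_0$ is small, so $\tilde V\ge-\kappa^{-1}(w+t_0)\tilde r$. Together these give
\[
\tilde V+K_*\tilde r\ge\min(1,t_0/\kappa_0)\,\tilde r .
\]
Hence $c\tilde r\le v\le3\tilde r$ on $Q_{\delta_1}$ if $\delta_1$ is small. The last assertion follows from Lemmas \ref{mixed} and \ref{data}. \qed

\medskip

The following improvement of the gradient bound is the key step.

\begin{lem}\label{improve}
There are universal constants $\delta,\eta\in(0,1)$ and $N_0$ with the following property. Let $(h,N)$ be admissible, $N\ge N_0$, $1\le k<n$ and $b_k\le h$. Suppose that on $Q_1$
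\[
|D\tilde V|\le1,\qquad |T_j\tilde V|\le\eta\quad\mbox{for } k<j<n .
\]
Then $|D\tilde V|\le\delta^3$ on $Q_\delta$.
\end{lem}

\pf With $v$ from Lemma \ref{barr} and a small universal $c_2$, set
\[
\Theta=v^{\frac1n}+c_2(\tilde r^{\frac1n}+\ell_0),\qquad \G=\F+\big(|\partial v|_A^2+|\partial\tilde r|_A^2\big)/\tilde r,
\]
where the norms are those of $\tilde A$. By (\ref{barrier}) and (\ref{amgm}), in the interior of $Q_{\delta_1}$,
\begin{equation}\label{Theta}
-L\Theta\ge c\,\tilde r^{\frac1n-1}\G,\qquad \tilde r^{\frac1n-1}\G\ge c\,\tilde\phi^{-\frac1n}/\tilde r .
\end{equation}
There is a universal $\theta>0$ with $\Theta\ge2\theta$ on $\partial Q_{\delta_1/2}\setminus\Gamma$. Fix a universal $\delta<\delta_1/2$ such that $\Theta\le\theta$ on $Q_\delta$.

Consider a sequence of solutions, boundary points and admissible pairs that satisfy the hypotheses, with the same universal bounds and the same $k$, and with $N\to\infty$ and $\eta\to0$. It suffices to show that $D\tilde V\to0$ uniformly on $Q_\delta$ along a subsequence.

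\smallskip

{\it Step 1: $\tilde V\to0$ uniformly on $Q_{\delta_1}$.} For $i\le k$ we have $\tilde B_{i\bar i}\le1/N$. So (\ref{chismall}) and Lemma \ref{hopf}(i), with $\xi=e_1$ and $\Sigma=\mathbb C^n$, give
\begin{equation}\label{upper}
\tilde V\le CN^{-\frac12}\tilde r\qquad\mbox{on } Q_{\delta_1}.
\end{equation}
The restriction of $\tilde\chi$ to $\Sigma_k$ is $O(N^{-1/2})$, so $\int_{\Sigma_k\cap\mathcal B'}|\tilde V|\to0$ by Lemma \ref{hopf}(ii).

Along a subsequence, $\tilde\rho$ converges in $C^2$ and $\tilde V$ converges uniformly in the flattened coordinates. On the slice $\Sigma_k$ of the limit box, the limit function is subharmonic and nonpositive, and it vanishes on a ball. By the strong maximum principle it vanishes on the whole slice. Since $\eta\to0$, it is independent of $\zeta_j$ for $k<j<n$ in the flattened coordinates. This proves Step 1.

\smallskip

{\it Step 2: $D\tilde V\to0$ uniformly on $\Gamma\cap Q_{\delta_1/2}$.} Fix a small $\epsilon>0$. For $q\in\Gamma\cap Q_{\delta_1/2}$ put
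\[
\psi=-\epsilon(\tilde r-\tilde r^2)-c_3\epsilon\,\ell_q,
\]
with $c_3$ small and universal. For large $N$, (\ref{psh}) gives $\tilde\chi+\ddb\psi\ge\frac12c_1\epsilon I$. By (\ref{phismall}), the determinant of this form exceeds $\tilde\phi$. On $\Gamma$ we have $\psi\le0=\tilde V$. On the rest of $\partial Q_{\delta_1}$ we have $\psi\le-c\epsilon\le\tilde V$ for large $N$, by Step 1. Hence $\psi\le\tilde V$ in $Q_{\delta_1}$, and $\partial_r\tilde V(q)\ge-\epsilon$. Together with (\ref{upper}) and $T\tilde V|_\Gamma=0$, this proves Step 2.

\smallskip

{\it Step 3: the two-constants estimate.} Let $F=\partial\tilde V/\partial\zeta_e$, where $e\le k$ or $e=n$. Fix $\Lambda\ge1$, and suppose that $\log|F|^2-\Lambda\Theta$ attains its maximum over $Q_{\delta_1/2}$ at an interior point. For these indices $e$, (\ref{log2}) holds with $m=CN^{-1/2}$. By (\ref{phismall}),
\[
|(\log\tilde\phi)_e|+|\Theta_e|\le CN^{-\frac1n}\tilde\phi^{-\frac1n}/\tilde r .
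\]
Also $\F+\sqrt\F\,|\partial\Theta|_A\le C\tilde r^{\frac1n-1}\G$. So (\ref{log2}) and (\ref{Theta}) give, at the maximum point,
\[
0\ge L(\log|F|^2-\Lambda\Theta)\ge\Lambda\big(c-CN^{-\frac1n}/|F|\big)\,\tilde r^{\frac1n-1}\G .
\]
Thus $|F|\le CN^{-1/n}$ there.

If instead the maximum is attained on $\Gamma$, then $F=o(1)$ at that point, by Step 2. On the remaining part of the boundary, $|F|^2e^{-\Lambda\Theta}\le Ce^{-2\Lambda\theta}$. In all cases
\[
|F|^2\le e^{\Lambda\theta}\,o(1)+Ce^{-\Lambda\theta}\qquad\mbox{on } Q_\delta .
\]
Let $N\to\infty$ and then $\Lambda\to\infty$. We conclude that $F\to0$ uniformly on $Q_\delta$. Hence $\partial_r\tilde V$, $T_y\tilde V$ and $T_i\tilde V$ for $i\le k$ tend to zero. The remaining derivatives tend to zero by hypothesis. \qed

\medskip

\noindent{\bf Proof of Proposition \ref{bdry}.} The bound on $f(0)$ is in Lemma \ref{data}. For the mixed terms, define in the original coordinates the increasing family of boxes
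\[
R(t)=\big\{|z_i|\le t/\sqrt{b_i+t}\ (i<n),\ |y|\le t,\ 0\le r\le t\big\}.
\]
The rescaled boxes of an admissible pair $(h,N)$ satisfy
\begin{equation}\label{boxes}
Q_1\subset R(\sqrt N\,h),\qquad Q_\sigma\supset R(\sigma^2h)\quad(0<\sigma\le1).
\end{equation}
Put $b_n=\kappa_0$. We show by downward induction on $k$ that there are universal constants $\epsilon_k>0$ and $C_k\ge1$ such that, on $R(\epsilon_kb_k)$,
\begin{equation}\label{Sk}
|\partial_rV|\le C_kb_k,\qquad |T_yV|\le C_kr,\qquad |T_iV|\le C_k\sqrt{b_i+b_k}\;r\quad(i<n).
\end{equation}
Taking $i=k$ in (\ref{Sk}) and using (\ref{Ain}), we then get $|A_{k\bar n}(0)|^2\le Cb_k$, as required.

For $k=n$, (\ref{Sk}) follows from Proposition \ref{grad} and (\ref{scale1}). Assume that it holds for $k+1$, and write $H=b_{k+1}$. Fix a universal $N\ge N_0$, large enough for Lemma \ref{barr}, such that
\[
N\ge\kappa_0/h_0,\qquad C_{k+1}N^{-\frac12}\le\min(\epsilon_{k+1},\eta/2).
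\]
Let $h_1=\min(\kappa_0,C_{k+1}H)/N$, so that $h_1\ge H/N$. If $b_k\ge h_1$, then $b_k\le H\le Nb_k$, and (\ref{Sk}) for $k$ follows at once from the case $k+1$.

Suppose $b_k<h_1$. Every pair $(h,N)$ with $h\le h_1$ is admissible. By (\ref{boxes}), its box $Q_1$ lies in $R(\epsilon_{k+1}H)$. For $k<j<n$ we have $H\le b_j$, so the induction hypothesis gives, on $Q_1$,
\begin{equation}\label{flat}
|T_j\tilde V|\le C_{k+1}\sqrt{2b_j}\;s_j/\kappa\le2C_{k+1}N^{-\frac12}\le\eta .
\end{equation}
For $h=h_1$ we have $\kappa\ge H$. The same computation then gives $|T_i\tilde V|\le C_{k+1}N^{-1/2}$ for all $i<n$. Also $|T_y\tilde V|\le C_{k+1}/N$, and $|\partial_r\tilde V|\le1$ by the choice of $h_1$. Thus
\begin{equation}\label{unit}
|D\tilde V|\le1\qquad\mbox{on } Q_1
\end{equation}
for $h=h_1$.

Suppose (\ref{unit}) holds for some $h$ with $b_k\le h\le h_1$. By (\ref{flat}) and Lemma \ref{improve}, $|D\tilde V|\le\delta^3$ on $Q_\delta$. Now replace $h$ by $\delta^2h$, keeping $N$. This multiplies $\tilde V$ by $\delta^{-4}$, and multiplies each of the lengths $s_i$ and $h$ by a factor at most $\delta$. So (\ref{unit}) holds for $\delta^2h$.

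By iteration, (\ref{unit}) holds for some $h$ with $b_k\le h<b_k/\delta^2$. For this $h$, Lemma \ref{barr} gives $|T\tilde V|\le C\tilde r$ on $Q_{\delta_1/2}$. In the original coordinates,
\[
|\partial_rV|\le Nh,\qquad |T_iV|\le C\sqrt{N(b_i+Nh)}\;r\qquad\mbox{on } R(\delta_1^2h/4).
\]
Since $N$ and $\delta$ are universal, and the bound on $T_yV$ is inherited, this proves (\ref{Sk}) for $k$. \qed

\section{$C^2_w$ and $C^{1,1}$ estimates}

It remains to carry the boundary estimate into the interior. In this section the coordinates at a maximum point are chosen so that $\omega_{i\bar j}=\delta_{ij}$ and $A={\rm diag}(\lambda_1,\dots,\lambda_n)$ there, with $\lambda_1$ the largest eigenvalue. Since $A-\chi=\ddb u$,
\begin{equation}\label{sym}
\partial_kA_{i\bar j}=\partial_iA_{k\bar j}+O(1),\qquad \partial_i\partial_{\bar i}A_{k\bar k}=\partial_k\partial_{\bar k}A_{i\bar i}+O(1).
\end{equation}
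The first estimate follows the treatment of the exponent $\frac1{n-1}$ in \cite{PG, Bl1}. It needs no bound on $|\nabla g|^2/g$, which may be large near $\partial M$.

\begin{pro}\label{lap}
$\chi_u\le C\omega$ on $\overline M$.
\end{pro}

\pf Maximize $\log A(\xi,\bar\xi)-\Lambda u$ over unit vectors $\xi$. By Proposition \ref{bdry}, we may assume that the maximum is at an interior point and that $\lambda_1\ge1$ there. The function $\log A_{1\bar1}-\log\omega_{1\bar1}-\Lambda u$ has a local maximum at this point. So $\partial_iA_{1\bar1}=O(\Lambda\lambda_1)$, by Proposition \ref{grad}. Differentiating the equation twice,
\[
LA_{1\bar1}\ge\sum_{i,j}\frac{|\partial_1A_{i\bar j}|^2}{\lambda_i\lambda_j}-p\frac{|g_1|^2}{g^2}-\frac Cg-C\F .
\]
By (\ref{sym}), the terms with $j=1$ sum to at least $|\partial A_{1\bar1}|_A^2/\lambda_1-C\Lambda\F$.

For the terms with $i=j\ge2$, put $a_i=\partial_1A_{i\bar i}/\lambda_i$. Then $\sum_ia_i=pg_1/g+O(1)$ and $a_1=O(\Lambda)$. Since $p\ge n-1$,
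\[
\sum_{i\ge2}|a_i|^2\ge\frac1{n-1}\Big|\sum_{i\ge2}a_i\Big|^2\ge p\frac{|g_1|^2}{g^2}-\frac{C\Lambda}g .
\]
Furthermore, $\F\ge(\lambda_1/\phi)^{\frac1{n-1}}\ge c\lambda_1^{\frac1{n-1}}/g$. Hence $L\log A_{1\bar1}\ge-C\Lambda\F/\lambda_1$. With (\ref{Lu}) this yields
\[
0\ge\big(c\Lambda-C-C\Lambda/\lambda_1\big)\F-n\Lambda .
\]
Fix $\Lambda$ large. As $\F\ge c\lambda_1^{\frac1{n-1}}$, we get $\lambda_1\le C$. \qed

\medskip

Interior real Hessian bounds of the next type are due to Chu-Tosatti-Weinkove \cite{CTW1} and Chu \cite{Chu}. We give a short proof based on Lemma \ref{log}, which uses only the $C^2$ norm of $\chi$.

\begin{pro}\label{real}
If $p=n$, then $|\nabla^2u|\le C$ on $\overline M$.
\end{pro}

\pf Let $S={\rm tr}_\omega A$ and $\beta=|\partial u|^2_\omega$. Both are bounded. Using the Chern connection of $\omega$, put $\mathcal H(\xi)=(u_{kl}-\Gamma^j_{kl}u_j)\xi^k\xi^l$. It suffices to bound $\mathcal H$. Maximize
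\[
\log|\mathcal H(\xi)|^2+(1+S)^2+\beta-\Lambda u
\]
over unit vectors $\xi$. By Proposition \ref{bdry}, we may assume that the maximum is interior. Extend $\xi$ with constant coefficients, and set
\[
F=\mathcal H(\xi),\qquad\Theta=\Lambda u-(1+S)^2-\beta+2\log|\xi|_\omega^2 .
\]
Then $\log|F|^2-\Theta$ has a local maximum. We may assume $|F|\ge1$, so all second derivatives of $u$ are $O(|F|)$ at the point.

The function $G=\phi^{1/n}$ is bounded in $C^2$, and $1/G\le\F$. In particular $Lu_k=O(\F)$. Define trace-free matrices $E_k$, and two nonnegative quantities, by
\[
(E_k)_{ij}=\frac{\partial_kA_{i\bar j}}{\sqrt{\lambda_i\lambda_j}}-\delta_{ij}\frac{G_k}G,\qquad
\mathcal E=\sum_k|E_k|^2,\qquad \mathcal P=\sum_{i,k}\frac{|u_{ik}|^2}{\lambda_i}.
\]
Differentiating $\log\det A=n\log G$ twice,
\[
\sum_i\frac{\partial_k\partial_lA_{i\bar i}}{\lambda_i}={\rm tr}(E_kE_l)+n\frac{G_{kl}}G,\qquad
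\sum_i\frac{\partial_k\partial_{\bar k}A_{i\bar i}}{\lambda_i}=|E_k|^2+n\frac{G_{k\bar k}}G .
\]
The first identity gives $|LF|\le C\mathcal E+C|F|\F$.

We claim that for all $i,j,k$,
\begin{equation}\label{third}
(\lambda_j^{-1}+\lambda_k^{-1})\,|\partial_kA_{i\bar j}|^2\le C(\mathcal E+|\partial S|_A^2+\F).
\end{equation}
If $k\ne j$, then $\partial_kA_{i\bar j}=\sqrt{\lambda_k\lambda_j}\,(E_i)_{kj}+O(1)$ by (\ref{sym}), and the eigenvalues are bounded. If $k=j\ne i$, then $\partial_kA_{i\bar j}=\sqrt{\lambda_i\lambda_j}\,(E_k)_{ij}$. In the remaining case, write $\partial_kA_{k\bar k}=S_k-\sum_{j\ne k}\partial_kA_{j\bar j}+O(1)$ and use the first case. This proves (\ref{third}).

The terms involving first derivatives of $\omega$ can now be absorbed by the Cauchy-Schwarz inequality. Using the second identity above and (\ref{sym}), we obtain
\[
L(1+S)^2\ge\mathcal E+|\partial S|_A^2-C\F,\qquad L\beta\ge\tfrac12\mathcal P-C\F .
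\]
Put $\mathcal R=\mathcal E+\mathcal P+|\partial S|_A^2$. Since $F_{\bar j}=\xi^i\xi^k\partial_kA_{i\bar j}+O(1)$, (\ref{third}) gives $\sum_j|F_{\bar j}|^2/\lambda_j\le C(\mathcal R+\F)$. Also $|\partial\Theta|_A^2\le C\Lambda^2(\mathcal R+\F)$. By (\ref{log1}) and (\ref{Lu}),
\[
0\ge\Big(\frac12-\frac{C\Lambda}{|F|}\Big)\mathcal R+\Big(c\Lambda-C-\frac{C\Lambda}{|F|}\Big)\F-n\Lambda .
\]
Fix $\Lambda$ large. Since $\mathcal R\ge\mathcal P\ge c|F|^2-C$, we conclude that $|F|\le C$. \qed

\medskip

Propositions \ref{grad}--\ref{real} prove Theorem \ref{apriori}, and with it Theorem \ref{main}.

\section{Applications}

The first application is the complex counterpart of \cite{GTW}, for the Laplacian.

\begin{cor}
Let $\Omega\Subset\mathbb C^n$ be strongly pseudoconvex with $C^{3,1}$ boundary. Let $\varphi\in C^{3,1}(\overline\Omega)$, and let $f\ge0$ with $f^{\frac1{n-1}}\in C^{1,1}(\overline\Omega)$. Then the Bedford-Taylor solution of
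\[
\det(u_{i\bar j})=f\ \mbox{ in }\Omega,\qquad u=\varphi\ \mbox{ on }\partial\Omega
\]
has bounded Laplacian. In particular $u\in C^{1,\alpha}(\overline\Omega)$ for all $\alpha<1$.
\end{cor}

\pf Adding a large multiple of a strictly plurisubharmonic defining function to $\varphi$ gives a subsolution. The solution given by Theorem \ref{main} is the Bedford-Taylor solution, by the uniqueness theorem of \cite{BT}. \qed

\medskip

For the real equation, a bound on the Laplacian controls all second derivatives.

\begin{cor}\label{realMA}
Let $\Omega\subset\mathbb R^n$ be a bounded domain with $C^{3,1}$ boundary, not necessarily convex. Let $f\ge0$ with $f^{\frac1{n-1}}\in C^{1,1}(\overline\Omega)$. Suppose $\underline u\in C^{3,1}(\overline\Omega)$ satisfies $D^2\underline u>0$ and $\det D^2\underline u\ge f$ on $\overline\Omega$. Then there is a unique locally convex $u\in C^{1,1}(\overline\Omega)$ with $\det D^2u=f$ almost everywhere and $u=\underline u$ on $\partial\Omega$.
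\end{cor}

\pf Apply Theorem \ref{main}(a) to $M=\Omega+\sqrt{-1}(\mathbb R^n/\mathbb Z^n)$, with $\chi=0$ and a suitably normalized flat metric. By uniqueness the solution is invariant under the torus. Its complex Hessian is therefore $\frac14D^2u$. \qed

\medskip

We return to Sasakian geometry. Let $S$ be a compact connected Sasakian manifold of dimension $2m+1\ge3$, with contact form $\eta$ and Reeb field $\xi$. Let $Y$ be a complex manifold of dimension $k\ge0$. The Reeb foliation of $S\times Y$ is transversely holomorphic. We write $\partial_B,\bar\partial_B$ for its basic operators.

\begin{cor}\label{sasaki}
Let $\Omega\Subset S\times Y$ be a Reeb-invariant domain with nonempty $C^{3,1}$ boundary. Suppose $\underline u\in C^{3,1}(\overline\Omega)$ is basic and $d\eta+\sqrt{-1}\partial_B\bar\partial_B\underline u$ is transversely positive on $\overline\Omega$. Then there is a unique basic $u\in C^{1,1}(\overline\Omega)$ such that $u=\underline u$ on $\partial\Omega$ and
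\[
d\eta+\sqrt{-1}\partial_B\bar\partial_Bu\ge0,\qquad(d\eta+\sqrt{-1}\partial_B\bar\partial_Bu)^{m+k}=0 .
\]
\end{cor}

\pf Let $t$ be the radial coordinate of the K\"ahler cone $C(S)$, and let $Z$ be the quotient of $C(S)$ by $t\mapsto2t$. The $(1,1)$-form $\theta=d\log t\wedge\eta$ descends to $Z$. Apply Theorem \ref{main}(b) to $\Omega\times S^1\subset Z\times Y$, with $f=0$ and the non-closed form $\chi=d\eta+\theta$. The flows of $\xi$ and $t\partial_t$ are holomorphic and preserve the data. By uniqueness they preserve the solution, which is therefore a basic function on $\Omega$.

For a basic function $u$ we have $\chi_u=\alpha+\theta$, where $\alpha=d\eta+\sqrt{-1}\partial_B\bar\partial_Bu$. This form is positive (semipositive) exactly when $\alpha$ is transversely positive (semipositive), and $\chi_u^{m+k+1}=(m+k+1)\,\alpha^{m+k}\wedge\theta$. So the two Dirichlet problems are equivalent. \qed

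\medskip

When $\Omega$ is the product of $S$ with an annulus and the boundary values are rotation invariant, Corollary \ref{sasaki} is the existence of $C^{1,1}$ geodesics in the space of Sasakian metrics \cite{GZ, Chu}.

\begin{rem}\label{sharp}
The exponent $\frac1{n-1}$ in Theorem \ref{main}(a) cannot be replaced by a larger one. This follows from the real examples of Wang \cite{W}, through the construction in Corollary \ref{realMA}; see also Pli\'s \cite{Pl}.

Nor can $C^{3,1}$ be replaced by $C^{3,\alpha}$, $\alpha<1$, for the boundary values. As in \cite{CNS}, consider $u=(1+\re z_n)^{2-\epsilon}$ on the unit ball, for small $\epsilon>0$. It is plurisubharmonic and solves the homogeneous equation, and its boundary values are of class $C^{3,1-2\epsilon}$. Its Laplacian is unbounded.
\end{rem}

\end{document}
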